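\documentclass[journal]{IEEEtran}
\usepackage{cite,amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\F}{\mathrm{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\avg}{avg}

\begin{document}
\title{Worst-Case Long-Memory AMP and the Gale--Berlekamp Switching Game}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that neither of the two classical bounds for the Gale--Berlekamp switching game is asymptotically tight. The value $G_n$ of the game is the minimum, over $n\times n$ sign matrices $A$, of the maximum of $x^{\T}Ay$ over sign vectors. Since the early 1970s, $G_n/n^{3/2}$ has been known to lie asymptotically between $\sqrt{2/\pi}=0.7978\ldots$ and $1$. The lower constant is raised to $2/3+(2/\pi)\{\sqrt3-\ln(2+\sqrt3)\}=0.9309\ldots$. The proof carries long-memory approximate message-passing (AMP) from random matrices to adversarial ones. A matrix-valued state evolution is established for every bounded matrix with small entries. The gains of a long-memory iteration are then designed via a generating function, whose convexity shows that no matrix is worse for the iteration than an orthogonal one. The same bound holds for all signed regular graphs of large degree. A separate random construction gives Hadamard matrices that bring the upper constant strictly below $1$.
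\end{abstract}

\section{Introduction}
\subsection{Switching Game}
\IEEEPARstart{T}{he} Gale--Berlekamp switching game, also known as unbalancing lights~\cite[Section~2.5]{AS}, is played on an $n\times n$ array of lights with one switch for each row and each column. An adversary chooses the initial pattern. The player then uses the switches to make the pattern as unbalanced as possible. The value of the game is
\begin{equation}
G_n=\min_{A\in\{\pm1\}^{n\times n}}\|A\|_{\infty\to1},
\end{equation}
with $\|A\|_{\infty\to1}=\max_{x,y\in\{\pm1\}^n}x^{\T}Ay$. The number $(n^2-G_n)/2$ is the covering radius of the Gale--Berlekamp code~\cite{FS,RV}. The ratio $G_n/n^{3/2}$ is the best constant in the real bilinear Kahane--Salem--Zygmund inequality~\cite{PR22}.

The classical bounds~\cite{BS,GW} are
\begin{equation}\label{classical}
\sqrt{2/\pi}-o(1)\le G_n/n^{3/2}\le 1+o(1).
\end{equation}
For the lower bound, the player sets the columns at random and then optimizes the rows. For the upper bound, the adversary uses a Hadamard matrix, whose operator norm is $\sqrt n$.

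Later work found exact values for small $n$~\cite{FS,CS} and upper bounds valid for all $n$~\cite{PR24}. To the best of our knowledge, neither constant in (\ref{classical}) has been improved. For a Hadamard matrix, $\|A\|_{\infty\to1}$ is the largest excess in its equivalence class~\cite{Best}. Sylvester matrices cannot improve the upper bound, because this quantity is $(1-o(1))n^{3/2}$ for them~\cite{Schmidt}. A related barrier for $\min_x\|Ax\|_\infty$ was recently broken by Reis and Song~\cite{RS}. This paper decides whether either bound in (\ref{classical}) is tight.

\subsection{Message-Passing}
The classical strategy multiplies by $A$ once. Further multiplications are hard to analyze, since they act on vectors that already depend on $A$. Approximate message-passing (AMP)~\cite{DMM} removes such dependencies with an Onsager correction, after which the iterates are asymptotically Gaussian and obey state evolution (SE)~\cite{BM}. Orthogonal/vector AMP~\cite{MP,RSF} and long-memory algorithms~\cite{OCW,Fan,Takeuchi} extend this principle to orthogonally invariant matrices.

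AMP is also an optimization method. Building on Subag~\cite{Subag}, Montanari~\cite{Montanari} maximized a Gaussian quadratic form over the cube by accumulating many small orthogonal increments. See also \cite{AMS}.

SE is known for several non-Gaussian and structured matrices, through expansions in trees and other diagrams~\cite{BLM,DLS,WZF,GJKP}. These results need randomness or orthogonality of the matrix, or conditions on its powers or diagrams. An adversary need not respect such conditions. For example, repeated rows make distinct coordinates of an iterate strongly correlated.

\subsection{Methodology}
We adopt the long-memory viewpoint of Takeuchi's convolutional AMP (CAMP)~\cite{Takeuchi}. CAMP handles a general spectrum with matrix-vector products alone, by letting the iteration remember its past. Its design has three steps. A general model identifies the corrections that keep messages Gaussian. A generating function, tied to the $\eta$-transform of the spectrum, determines the coefficients. The nonlinearities are chosen last.

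Our argument has loosely analogous steps for a deterministic matrix. First, all randomness is placed in Gaussian seeds, and the correction is implemented by Wick products. The resulting SE tracks entire $N\times N$ covariance matrices. The tree structure comes from \cite{BLM,GJKP}, and the use of vanishing contractions to prove Gaussianity comes from \cite{NP}.

Second, scalar coefficients are replaced by a diagonal gain matrix. For even nonlinearities, the covariance recursion has the same nonzero eigenvalues as a self-adjoint operator. Its generating function is an $\eta$-transform, which Jensen's inequality bounds in terms of the row norms alone. This step removes the need to know the spectrum.

Third, the increments are accumulated as in \cite{Montanari}. We use the martingale that ends at the sign of a Brownian motion, which also appears in the rounding scheme of \cite{EN}.

\subsection{Contributions}
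Define
\begin{equation}\label{kappa}
\kappa=\frac23+\frac2\pi\left\{\sqrt3-\ln(2+\sqrt3)\right\}=0.9309\ldots.
\end{equation}
The main conclusion (Corollaries~\ref{cor_game} and \ref{cor_upper}) is
\begin{equation}\label{main}
\kappa\le\liminf_{n\to\infty}\frac{G_n}{n^{3/2}}
\le\limsup_{n\to\infty}\frac{G_n}{n^{3/2}}\le1-10^{-7}.
\end{equation}

It rests on four contributions. The first (Theorem~\ref{th_SE} in Section~\ref{sec2}) is an SE that assumes only a bounded norm and small entries.

The second (Theorems~\ref{th_gain} and \ref{th_stage} in Section~\ref{sec3}) is a long-memory iteration with a performance guarantee that does not depend on the spectrum.

The third (Theorem~\ref{th_lower} in Section~\ref{sec3}) is the lower bound $\kappa$ for every symmetric matrix with unit rows and small entries. In this class, $\kappa$ is within $4\%$ of the best possible constant.

The fourth (Theorem~\ref{th_upper} in Section~\ref{sec4}) is the upper bound in (\ref{main}). Its proof does not use AMP, and its constant is not optimized. We do not determine the limit of $G_n/n^{3/2}$ or prove that it exists.

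\subsection{Organization}
Section~\ref{sec2} presents the SE framework. Section~\ref{sec3} designs the iteration and derives the lower bound. Section~\ref{sec4} treats upper bounds, and Section~\ref{sec5} concludes. The theorems are proved in the appendices.

\subsection{Notation}
The Euclidean and operator norms are written $\|\cdot\|$, and the Frobenius norm is $\|\cdot\|_{\F}$. The entrywise product is $\circ$, and the positive semidefinite order is $\preceq$. A correlation matrix is a positive semidefinite matrix with unit diagonal. We put $\Cov(x,y)=\E[xy^{\T}]$ and $\Cov(x)=\Cov(x,x)$. The monic Hermite polynomials for $\mathcal N(0,t)$ are $H_k(\cdot;t)$, with second moments $k!t^k$.

Limits are taken as $N\to\infty$, uniformly in the coordinate $i$. Tensor orders, polynomial coefficients, and numbers of terms do not depend on $N$. A matrix is \emph{bounded} if its operator norm is $O(1)$. For bounded $N\times N$ matrices, write
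\begin{align*}
A\simeq B&\quad\text{if }\textstyle\sum_{i,j}(A_{ij}-B_{ij})^2=o(N),\\
A\sim B&\quad\text{if }\textstyle\sum_{i,j}(A_{ij}-B_{ij})^4=o(N).
\end{align*}
The relation $A\simeq B$ implies $A\sim B$ and $\Tr(A-B)=o(N)$. It is preserved by ordinary and entrywise multiplication with bounded matrices. A bounded matrix $A$ with entries $o(1)$ satisfies $A\sim0$. Finally, the Cauchy--Schwarz inequality gives
\begin{equation}\label{upgrade}
A\sim A',\ B\sim B'\quad\Longrightarrow\quad A\circ B\simeq A'\circ B'.
\end{equation}

\section{Worst-Case Framework}\label{sec2}
\subsection{Definitions and Assumptions}
For a real symmetric $N\times N$ matrix $M$, define the half-range
\begin{equation}
w(M)=\frac12\left(\max_{x\in\{\pm1\}^N}x^{\T}Mx-\min_{x\in\{\pm1\}^N}x^{\T}Mx\right).
\end{equation}
The problem will be reduced to matrices of the following type.

\begin{assumption}\label{ass}
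The matrix $M$ is deterministic and symmetric, with $\max_{i,j}|M_{ij}|=o(1)$ and all row norms at most $1$. For constants $L>0$ and $\nu\in(0,1]$, it satisfies $\|M\|\le L$ and $\Tr(M^2)\ge\nu^{2/3}N$.
\end{assumption}

Let $\omega$ be a standard Gaussian vector of any finite dimension, called the seed. For a tensor $T$ of order $d$, let $\mathcal I(T)$ be the Wick-ordered polynomial $\sum T_{a_1\cdots a_d}:\!\omega_{a_1}\cdots\omega_{a_d}\!:$. The $d$ index positions are called legs. We use the following standard facts~\cite{Janson}.
\begin{itemize}
\item The product $\mathcal I(T)\mathcal I(T')$ is the sum, over all partial matchings between the legs of $T$ and those of $T'$, of $\mathcal I$ applied to the corresponding contraction. Its expectation is the sum over complete matchings. In particular, $\E[\mathcal I(T)^2]\le d!\|T\|_{\F}^2$.
\item On polynomials of bounded degree, the $L^p$ norms with $1\le p<\infty$ are equivalent, uniformly in the dimension.
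\end{itemize}
The Wick product is the bilinear extension of $\mathcal I(T)\diamond\mathcal I(T')=\mathcal I(T\otimes T')$. It is applied entrywise to vectors.

For a set $S$ of legs, let $T[S]$ be the matrix whose rows are indexed by the legs in $S$ and whose columns are indexed by the other legs.

\begin{definition}
A family $(T_i)_{i=1}^N$ of deterministic tensors of order $d\ge1$ is \emph{regular} if $\|\sum_iT_i[S]T_i[S]^{\T}\|=O(1)$ for every nonempty $S$. It is \emph{diffuse} if, in addition, $\max_i\|T_i[S]\|=o(1)$ for every nonempty proper $S$.
\end{definition}

\begin{definition}
A \emph{message} is a finite sum of random vectors $(\mathcal I(T_i))_{i=1}^N$ with diffuse families $(T_i)$.
\end{definition}

Taking $S$ to be all legs shows that a regular family has $\|T_i\|_{\F}=O(1)$ and produces a random vector with bounded covariance. A bounded linear image of the seed is a message. Sums of messages are messages, and so are their images under bounded deterministic diagonal matrices.

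\subsection{State Evolution}
\begin{theorem}\label{th_SE}
Let $x^1,\ldots,x^r$ and $y^1,\ldots,y^{r'}$ be messages. Put $f=x^1\diamond\cdots\diamond x^r$ and $g=y^1\diamond\cdots\diamond y^{r'}$.
\begin{enumerate}
\item The matrix $\Cov(f)$ is bounded. If $r\ge2$ and $W$ is a bounded deterministic $N\times N$ matrix with entries $o(1)$, then $Wf$ is a message.
\item Let $r,r'\ge2$. If $r\ne r'$, then $\Cov(f,g)\simeq0$. If $r=r'$, then
\begin{equation}\label{SE}
\Cov(f,g)\simeq\sum_{\pi}\Cov(x^1,y^{\pi(1)})\circ\cdots\circ\Cov(x^r,y^{\pi(r)}),
\end{equation}
where $\pi$ runs over the permutations of $\{1,\ldots,r\}$.
\item Each joint moment of $(x_i^1,\ldots,x_i^r)$ differs by $o(1)$ from that of the centered Gaussian vector with the same covariance. If messages $x$ and $z$ satisfy $\E[x_i^2]=t$ and $\E[x_iz_i]=0$, then $x_i^{\diamond k}\diamond z_i-H_k(x_i;t)z_i\to0$ in $L^2$.
\end{enumerate}
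\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app_SE}.
\end{IEEEproof}

Theorem~\ref{th_SE} does not claim that distinct coordinates are nearly independent. Their correlations are retained in (\ref{SE}).

\section{Lower Bound}\label{sec3}
\subsection{Long-Memory Iteration}
We run one process for $M$ and one for $-M$, indexed by a sign $s$. A \emph{state at time} $t>0$ is a pair of messages $x^+,x^-$ such that $\E[(x_i^s)^2]=t$ for all $i$ and $\Cov(x^+)\sim\Cov(x^-)$. The state accumulates the outputs of all earlier stages.

One stage takes a state and an even polynomial $u$. Let $a$ and $b$ be the mean and standard deviation of $u$ under $\mathcal N(0,t)$, and suppose that $a,b>0$. Put $\alpha=a/b$ and expand $u=a+b\sum_k\gamma_kH_k(\cdot;t)$, where $k\ge2$ is even. Define
\begin{equation}\label{R}
v^s=\sum_k\gamma_k(x^s)^{\diamond k},\qquad
R=\sum_k k!\gamma_k^2\Cov(x^+)^{\circ k}.
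\end{equation}
Since $\sum_kk!\gamma_k^2t^k=1$, the matrix $R$ is a correlation matrix. Since $k$ is even, $0\le R_{ij}\le\Cov(x^+)_{ij}^2/t^2$. Hence $R$ has nonnegative entries and bounded row sums.

Let $\xi\sim\mathcal N(0,I_N)$ be a new block of the seed. For $c>0$ and a positive diagonal matrix $D$, put $y=(cD)^{1/2}\xi$ and $z_0^s=y$. The iteration is
\begin{equation}\label{iteration}
f_k^s=\alpha y+v^s\diamond z_k^s,\qquad z_{k+1}^s=y+sDMf_k^s.
\end{equation}

By Property~3) of Theorem~\ref{th_SE}, $bf_k^s$ is asymptotically $u(x^s)\circ z_k^s-a(z_k^s-y)$. The last term subtracts the part of $z_k^s$ produced by $M$, weighted by the mean derivative $a$. This is the form of correction used in the general error model of \cite{Takeuchi}.

\subsection{Design of the Gains}
The gain matrix $D$ must give every coordinate unit variance at the fixed point of SE. Define, for $a,b\ge0$,
\begin{equation}
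\Psi(a,b)=\begin{cases}a^2+b^2&\text{if }a\ge b,\\2ab&\text{if }a\le b.\end{cases}
\end{equation}

\begin{theorem}\label{th_gain}
Suppose that Assumption~\ref{ass} holds. Let $R$ be a correlation matrix with nonnegative entries and row sums at most a constant $r$. Let $a,b,\epsilon>0$ and $\alpha=a/b$. There are a constant $c>0$, a bounded positive diagonal matrix $D$, and a bounded correlation matrix $C$ such that
\begin{equation}\label{fixed}
C=cD+DMKMD,\qquad K=\alpha^2cD+R\circ C,
\end{equation}
\begin{equation}\label{gain}
\frac{2ab}{N}\Tr(DMKM)\ge\nu\Psi(a,b)-\epsilon.
\end{equation}
Furthermore, for some $\delta\in(0,1)$ independent of $N$, the map $\Phi(V)=DM(R\circ V)MD$ satisfies
\begin{equation}\label{contract}
\|\Phi^k(V)\|\le\delta^{-1}(1-\delta)^k\|V\|
\end{equation}
for all $k$ and all symmetric $V$.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app_gain}.
\end{IEEEproof}

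\subsection{Energy of One Stage}
The left-hand side of (\ref{gain}) is the energy gained in one stage, averaged over the two signs.

\begin{theorem}\label{th_stage}
Suppose that Assumption~\ref{ass} holds. Fix a state, a polynomial $u$ as above, and $\epsilon>0$. There are messages $z^+$ and $z^-$, odd in a new block of the seed, with $\E[(z_i^s)^2]=1$ for all $i$ and $\Cov(z^+)\sim\Cov(z^-)$, such that $m^s=az^s+bv^s\diamond z^s$ satisfies
\begin{equation}\label{stage}
\liminf_{N\to\infty}\frac1{2N}\sum_{s=\pm}s\,\E[(m^s)^{\T}Mm^s]\ge\nu\Psi(a,b)-\epsilon.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app_stage}.
\end{IEEEproof}

\subsection{Worst-Case Guarantee}
Accumulating the stages gives the main theorem. It makes no assumption on the operator norm.

\begin{theorem}\label{th_lower}
For every $\epsilon>0$ there is $\delta>0$ with the following property. If a real symmetric $N\times N$ matrix $M$ has rows of norm $1$ and $\max_{i,j}|M_{ij}|\le\delta$, then $w(M)\ge(\kappa-\epsilon)N$.
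\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app_lower}.
\end{IEEEproof}

\begin{corollary}\label{cor_game}
Every $A\in\{\pm1\}^{n\times n}$ satisfies $\|A\|_{\infty\to1}\ge(\kappa-o(1))n^{3/2}$, uniformly in $A$.
\end{corollary}
\begin{IEEEproof}
Use $M=n^{-1/2}\left(\begin{smallmatrix}0&A\\A^{\T}&0\end{smallmatrix}\right)$, for which $N=2n$ and $w(M)=2n^{-1/2}\|A\|_{\infty\to1}$.
\end{IEEEproof}

\begin{corollary}
For every $d$-regular simple graph with $N$ vertices and edge set $E$, and all edge signs $a_{ij}$,
\begin{equation}
\max_{x\in\{\pm1\}^N}\Big|\sum_{\{i,j\}\in E}a_{ij}x_ix_j\Big|\ge\left(\frac\kappa2-o(1)\right)N\sqrt d
\end{equation}
as $d\to\infty$, uniformly in the graph and the signs.
\end{corollary}
\begin{IEEEproof}
Apply Theorem~\ref{th_lower} to the signed adjacency matrix divided by $\sqrt d$, and use $\max_x|x^{\T}Mx|\ge w(M)$.
\end{IEEEproof}

\section{Upper Bounds}\label{sec4}
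\subsection{Hadamard Matrices}
We randomize Sylvester's doubling construction by inserting independent signed permutations in every branch.

\begin{theorem}\label{th_upper}
There is an integer $\ell$ with the following property. If $m$ is a sufficiently large order of a Hadamard matrix, then some Hadamard matrix $A$ of order $n=2^\ell m$ satisfies $\|A\|_{\infty\to1}\le(1-10^{-7})n^{3/2}$.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app_upper}.
\end{IEEEproof}

\begin{corollary}\label{cor_upper}
The upper bound in (\ref{main}) holds.
\end{corollary}
\begin{IEEEproof}
Paley's construction gives the orders $m=p+1$ for primes $p\equiv3\pmod4$, and the ratio of consecutive such primes tends to $1$. Passing to a submatrix does not increase $\|\cdot\|_{\infty\to1}$.
\end{IEEEproof}

\subsection{Real Matrices}
\begin{remark}\label{rem}
The constant in Theorem~\ref{th_lower} cannot exceed $\sqrt{15}/4=0.9682\ldots$. This follows from a known first-moment bound~\cite{GLPV}. A Haar orthogonal $n\times n$ matrix $O$ has entries $o(1)$ with high probability, and $\Pr(x^{\T}Oy\ge\rho n)\le(1-\rho^2)^{(n-1)/2}$ for fixed sign vectors. The union bound over $4^n$ pairs succeeds when $1-\rho^2<1/16$.
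\end{remark}

\section{Conclusions}\label{sec5}
Both classical bounds for the switching game can be improved by a constant factor. The gap between the two constants falls from about $0.202$ to about $0.069$. The lower bound shows that long-memory AMP can be analyzed for a matrix chosen by an adversary, provided that SE tracks full covariance matrices.

The existence and value of the limit of $G_n/n^{3/2}$ remain open. The martingale in Appendix~\ref{app_lower} was chosen because its integrand is an even function of the current state, and other choices may do better. It is also open whether sign matrices can attain the constant $\sqrt{15}/4$ in Remark~\ref{rem}.

\appendices
\section{Proof of Theorem~\ref{th_SE}}\label{app_SE}
By multilinearity, it suffices to prove the closure property and the expansions below when each message comes from one diffuse family. Write $x_j^l=\mathcal I(T_j^l)$ and $P_j=T_j^1\otimes\cdots\otimes T_j^r$. For a set $S$ of legs of $P_j$, let $S_l$ be its part in factor $l$, and put $X_j^l=T_j^l[S_l]$. Then $P_j[S]=\bigotimes_lX_j^l$.

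\subsection{Property 1)}
Let $S$ be nonempty, say $S_1\ne\emptyset$. All $\|X_j^l\|$ are $O(1)$, so
\[
P_j[S]P_j[S]^{\T}\preceq O(1)\,X_j^1(X_j^1)^{\T}\otimes I.
\]
Thus $(P_j)$ is regular, and $\Cov(f)$ is bounded. The family $Q_i=\sum_jW_{ij}P_j$ is also regular, because
\[
\sum_iQ_i[S]Q_i[S]^{\T}\preceq\|W\|^2\sum_jP_j[S]P_j[S]^{\T}.
\]

Now let $S$ be nonempty and proper. Since $r\ge2$, there are two distinct factors, say $1$ and $2$, such that factor $1$ has a leg in $S$ and factor $2$ has a leg outside $S$. We can write
\[
P_j[S]=(X_j^1\otimes I)\,Y_j\,(I\otimes X_j^2\otimes I),\qquad\|Y_j\|=O(1),
\]
where $Y_j$ contains the other factors. By the Cauchy--Schwarz inequality, $\|Q_i[S]\|$ is at most
\[
O(1)\max_j|W_{ij}|\,\Big\|\sum_jX_j^1(X_j^1)^{\T}\Big\|^{1/2}\Big\|\sum_j(X_j^2)^{\T}X_j^2\Big\|^{1/2}.
\]
Both sums are bounded by regularity. Hence $(Q_i)$ is diffuse.

\subsection{Property 2)}
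Write $g_k=\mathcal I(P_k')$, where $P'_k$ has $r'$ factors. Then $\E[f_jg_k]$ is a sum over bijections between the legs of $P_j$ and those of $P_k'$. The bijections that map every factor onto a factor exist only if $r=r'$, and they give exactly the right-hand side of (\ref{SE}).

Fix any other bijection, use it to identify the legs, and let $Z_{jk}$ be its contribution. The two partitions of the legs into factors differ. After exchanging $f$ and $g$ if necessary, some factor $A_j$ of $P_j$ therefore meets at least two factors of $P_k'$. Write $P_j=A_j\otimes B_j$. Since $r\ge2$, the family $(B_j)$ has positive order, and it is regular by the preceding subsection. Group the factors of $P_k'$ as $E_k\otimes F_k$ so that both groups meet $A_j$. Name the groups so that $F_k$ meets $B_j$.

The legs fall into four classes $AE$, $AF$, $BE$, and $BF$, of which only $BE$ can be empty. Regard $A_j$, $E_k$, $F_k$, and $B_j$ as matrices of shapes $AE\times AF$, $AE\times BE$, $AF\times BF$, and $BE\times BF$. Then
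\[
|Z_{jk}|=|\langle A_j^{\T}E_k,F_kB_j^{\T}\rangle|\le\|A_j\|\,\|E_k\|_{\F}\,\|F_kB_j^{\T}\|_{\F}.
\]
Diffuseness gives $\|A_j\|=o(1)$. Regularity gives
\[
\sum_{j,k}\|F_kB_j^{\T}\|_{\F}^2\le\Big\|\sum_jB_j^{\T}B_j\Big\|\sum_k\|F_k\|_{\F}^2=O(N).
\]
Therefore $\sum_{j,k}Z_{jk}^2=o(N)$.

\subsection{Property 3)}
Fix a coordinate $i$ and omit it. For one more message $x^0=\mathcal I(T^0)$, we claim that
\begin{equation}\label{wick}
x^0f=x^0\diamond f+\sum_{l=1}^r\E[x^0x^l]\,f^{(l)}+o(1)\quad\text{in }L^2,
\end{equation}
where $f^{(l)}$ is the Wick product with $x^l$ omitted.

In the product formula, the empty matching gives the first term. The matchings of all legs of $T^0$ with all legs of one $T^l$ give the second. In any other matching, some $T^l$ shares with $T^0$ a nonempty set of legs that is proper in at least one of the two tensors. Their contraction has Frobenius norm $o(1)$, by diffuseness and $\|XY\|_{\F}\le\|X\|\|Y\|_{\F}$. Contracting with the remaining factors multiplies this bound by $O(1)$. This proves (\ref{wick}).

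The error in (\ref{wick}) has bounded degree, so it vanishes in every $L^p$ with $p<\infty$. We may thus iterate (\ref{wick}) to expand an ordinary product in Wick products. Nonempty Wick products have mean zero. Hence every joint moment equals, up to $o(1)$, the sum over pairings of products of covariances, which is the Gaussian moment.

Finally, (\ref{wick}) gives $x\,x^{\diamond k}=x^{\diamond(k+1)}+kt\,x^{\diamond(k-1)}+o(1)$, which is the Hermite recursion. It also gives $z\,x^{\diamond k}=z\diamond x^{\diamond k}+o(1)$. These two relations prove the last statement.

\section{Proof of Theorem~\ref{th_gain}}\label{app_gain}
\subsection{Fixed Point}
Let $c>0$ be arbitrary for now. Consider the compact convex set of pairs $(D,C)$ in which $D$ is diagonal with entries $d_i\in[0,1/c]$ and $C$ is a correlation matrix. Given such a pair, put $K=\alpha^2cD+R\circ C\succeq0$ and $q_i=(MKM)_{ii}$. Let $d_i'$ be the positive root of $cd+q_id^2=1$, and put $C'=cD'+D'MKMD'$. The map $(D,C)\mapsto(D',C')$ is continuous and preserves the set. Brouwer's theorem gives a solution of (\ref{fixed}), with
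\begin{equation}\label{diag}
cd_i+q_id_i^2=1.
\end{equation}

The absolute row sums of $R\circ C$ are at most $r$. Hence $q_i\le\|K\|\le\alpha^2+r$, and $\|C\|=O(1)$. By (\ref{diag}), the $d_i$ are bounded below by a positive constant. Thus $C\succeq cD\succeq\delta\|C\|I$ for a constant $\delta\in(0,1)$.

The map $\Phi$ preserves the order $\preceq$, by the Schur product theorem. Equation (\ref{fixed}) gives $\Phi(C)\preceq C-cD\preceq(1-\delta)C$. Since $\pm V\preceq\|V\|C/(\delta\|C\|)$, we obtain (\ref{contract}).

\subsection{Generating Function}
Because $R_{ij}\ge0$, we can define a real matrix $\Xi$ by $\Xi_{ij}=(d_id_jR_{ij})^{1/2}$. The operator
\[
\mathcal T(V)=\Xi\circ\{M(\Xi\circ V)M\}
\]
is self-adjoint on symmetric matrices with the trace inner product. Both $\mathcal T$ and $\Phi$ are cyclic rearrangements of the composition $V\mapsto M\{R\circ(DVD)\}M$. They therefore have the same nonzero eigenvalues. By (\ref{contract}), the spectrum of $\mathcal T$ lies in $(-1,1)$.

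Let $\mu$ be the spectral measure of $\mathcal T$ at the unit vector $I/\sqrt N$, and let $\eta(x)=\int(1+x\lambda)^{-1}d\mu(\lambda)$ be its $\eta$-transform. Put
\[
U=(1+\alpha^2)cI+\Xi\circ(MKM).
\]
Equation (\ref{fixed}) gives $\Xi\circ U=K$. Hence $U=(1+\alpha^2)cI+\mathcal T(U)$, and
\[
\frac{\Tr U}N=(1+\alpha^2)c\sum_{k\ge0}\frac{\Tr\mathcal T^k(I)}N=(1+\alpha^2)c\,\eta(-1).
\]
Let $h=N^{-1}\sum_id_i^{-1}$. By (\ref{diag}),
\begin{equation}\label{hc}
N^{-1}\Tr(DMKM)=N^{-1}\sum_id_iq_i=h-c.
\end{equation}
Computing $\Tr U$ from its definition now yields
\begin{equation}\label{eta}
h+\alpha^2c=(1+\alpha^2)c\,\eta(-1).
\end{equation}
This identity plays the role of the $\eta$-transform equation for the tap coefficients in \cite[Theorem~3]{Takeuchi}.

\subsection{Convexity}
The mean of $\mu$ is $\theta=N^{-1}\sum_{i,j}M_{ij}^2d_id_j<1$. Jensen's inequality gives $\eta(-1)\ge1/(1-\theta)$.

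Put $\tau=\Tr(M^2)/N$. Under the probability weights $M_{ij}^2/(\tau N)$, the mean of $(d_i^{-1}+d_j^{-1})/2$ is at most $h/\tau$, because the row norms are at most $1$. Also $d_id_j\ge\{(d_i^{-1}+d_j^{-1})/2\}^{-2}$. A second use of Jensen's inequality gives $\theta\ge\tau^3/h^2\ge\nu^2/h^2$. Consequently, $h>\nu$, and (\ref{eta}) implies
\begin{equation}\label{hineq}
(h+\alpha^2c)(1-\nu^2/h^2)\ge(1+\alpha^2)c.
\end{equation}

If $\alpha\le1$, choose $c=\epsilon/(2ab)$. Then (\ref{gain}) follows from (\ref{hc}) and $h>\nu$.

If $\alpha>1$, choose $c=\nu(\alpha^2-1)/(2\alpha)$. The left-hand side of (\ref{hineq}) is strictly increasing for $h>\nu$, and equality holds at $h=\nu\alpha$. Hence $h\ge\nu\alpha$, and
\[
2ab(h-c)\ge\nu ab(\alpha^2+1)/\alpha=\nu(a^2+b^2).
\]

\section{Proof of Theorem~\ref{th_stage}}\label{app_stage}
Apply Theorem~\ref{th_gain} to the matrix $R$ in (\ref{R}), with $\epsilon/2$ in place of $\epsilon$, and run (\ref{iteration}). Below, $\epsilon_k$ denotes numbers that do not depend on $N$ and tend to zero as $k\to\infty$. Limits in $N$ are taken at fixed $k$.

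\subsection{Covariances}
The matrix $DM$ is bounded and has entries $o(1)$. By Property~1) of Theorem~\ref{th_SE}, each $z_k^s$ is a message. It is odd in $\xi$.

Any message $z$ that is odd in a new block of the seed satisfies $\Cov(z,x^s)=0$. Thus (\ref{SE}) and (\ref{upgrade}) give, for both signs,
\begin{equation}\label{vcov}
\Cov(v^s\diamond z)\simeq R\circ\Cov(z).
\end{equation}
In particular, $\E\|v^s\diamond z\|^2=\E\|z\|^2+o(N)$.

The vector $v^s\diamond z_k^s$ contains only tensors of order at least three, so it is uncorrelated with $y$. Therefore
\begin{align*}
\Cov(f_k^s)&\simeq\alpha^2cD+R\circ\Cov(z_k^s),\\
\Cov(z_{k+1}^s)&=cD+2s\alpha cDMD+DM\Cov(f_k^s)MD.
\end{align*}
Here $DMD\sim0$. Define $C_0=cD$, $K_k=\alpha^2cD+R\circ C_k$, and $C_{k+1}=cD+DMK_kMD$. Induction with (\ref{upgrade}) shows that
\begin{equation}\label{both}
\Cov(z_k^s)\sim C_k,\qquad\Cov(f_k^s)\simeq K_k
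\end{equation}
for both signs. Since $C_k-C=\Phi^k(C_0-C)$, (\ref{contract}) gives $\|C_k-C\|+\|K_k-K\|\le\epsilon_k$.

The differences $e_k=z_{k+1}^s-z_k^s$ obey $e_{k+1}=sDM(v^s\diamond e_k)$. Hence $\Cov(e_k)\simeq\Phi^k(\Cov(e_0))$. Since $f_{k+1}^s-f_k^s=v^s\diamond e_k$, we obtain
\begin{equation}\label{cauchy}
\E\|f_{k+1}^s-f_k^s\|^2\le\epsilon_kN+o(N).
\end{equation}

\subsection{Energy}
From (\ref{iteration}) and $a=b\alpha$,
\[
az_{k+1}^s+bv^s\diamond z_{k+1}^s=saDMf_k^s+bf_{k+1}^s.
\]
By (\ref{both}), (\ref{cauchy}), and $\|M\|\le L$, replacing this vector by $\hat m^s=(saDM+bI)f_k^s$ changes its expected quadratic form by at most $\epsilon_kN+o(N)$. By (\ref{both}),
\begin{align*}
s\,\E[(\hat m^s)^{\T}M\hat m^s]={}&2ab\Tr(MDMK_k)+o(N)\\
&+s\Tr\{(a^2MDMDM+b^2M)K_k\}.
\end{align*}
The last term cancels in the average over $s$. For large $k$, (\ref{gain}) thus gives (\ref{stage}) for $z_{k+1}^s$, with error $\epsilon/2+\epsilon_k$.

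\subsection{Normalization}
Let $\rho_i^s=\E[(z_{k+1,i}^s)^2]$. Take another new standard Gaussian block $\xi'$, and set
\[
z_i^s=\frac{z_{k+1,i}^s}{\sqrt{\max\{1,\rho_i^s\}}}+\sqrt{\max\{0,1-\rho_i^s\}}\,\xi_i'.
\]
This is a message with unit variances that is odd in $(\xi,\xi')$. By (\ref{both}) and $C_{ii}=1$,
\[
\E\|z^s-z_{k+1}^s\|^2\le\sum_i|\rho_i^s-1|\le\epsilon_kN+o(N).
\]
By (\ref{vcov}), the energy again changes by at most $\epsilon_kN+o(N)$.

Finally, (\ref{both}) gives $\sum_i(\rho_i^+-\rho_i^-)^2=o(N)$. The diagonal scalings and the added variances for the two signs therefore agree up to $\simeq$. Hence $\Cov(z^+)\sim\Cov(z^-)$. Taking $k$ large completes the proof.

\section{Proof of Theorem~\ref{th_lower}}\label{app_lower}
\subsection{Scalar Martingale}
Let $B_t$ be a standard Brownian motion. It\^o's formula for the martingale $\E[\sgn B_1\mid B_t]$ gives
\[
\sgn B_1=\int_0^1u(t,B_t)\,dB_t,\quad
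u(t,x)=\sqrt{\frac{2}{\pi(1-t)}}\,e^{-\frac{x^2}{2(1-t)}}.
\]
The mean $a(t)$ and standard deviation $b(t)$ of $u(t,B_t)$ satisfy
\[
a(t)^2=\frac2\pi,\qquad a(t)^2+b(t)^2=\frac{2}{\pi\sqrt{1-t^2}}.
\]
Thus $a(t)\ge b(t)$ exactly when $t\le\sqrt3/2$. Substituting $p=\sqrt{1-t^2}$ on the remaining interval gives
\begin{align}
\int_0^1\Psi(a(t),b(t))\,dt&=\frac23+\frac4\pi\int_0^{1/2}\sqrt{\frac p{1+p}}\,dp\nonumber\\
&=\kappa.\label{integral}
\end{align}

Fix $\epsilon\in(0,1)$. The map $t\mapsto u(t,B_t)$ is continuous in $L^2$ on $[0,1)$, and $\int_0^1\E[u(t,B_t)^2]dt=1$. Even polynomials are dense among even functions in Gaussian $L^2$. We can therefore choose $0<t_1<\cdots<t_{J+1}=1$ and even polynomials $u_1,\ldots,u_J$ with two properties. First, $u_j(B_{t_j})$ has mean $a_j>0$ and standard deviation $b_j>0$. Second,
\begin{equation}\label{approx}
\int_0^1\E[\{u(t,B_t)-\bar u_t\}^2]\,dt\le\epsilon^2,
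\end{equation}
where $\bar u_t=u_j(B_{t_j})$ on $[t_j,t_{j+1})$ and $\bar u_t=0$ on $[0,t_1)$.

Put $\Delta_j=t_{j+1}-t_j$. The pair (mean, standard deviation) is a $1$-Lipschitz function on $L^2$, and $|\Psi(p)-\Psi(p')|\le2(\|p\|+\|p'\|)\|p-p'\|$. Hence (\ref{integral}) and (\ref{approx}) imply
\begin{equation}\label{sum}
\sum_j\Delta_j\Psi(a_j,b_j)\ge\kappa-6\epsilon.
\end{equation}

\subsection{Bounded Matrices}
Suppose that Assumption~\ref{ass} holds. Start from $x_1^\pm=\sqrt{t_1}\,\xi_0$, with $\xi_0\sim\mathcal N(0,I_N)$. At stage $j$, apply Theorem~\ref{th_stage} to $x_j^\pm$ and $u_j$. Denote its outputs by $z_j^s$ and $m_j^s$, and put $x_{j+1}^s=x_j^s+\sqrt{\Delta_j}z_j^s$. Since $z_j^s$ is odd in a new block, $x_{j+1}^\pm$ is a state at time $t_{j+1}$.

Let $F^s=\sum_j\sqrt{\Delta_j}m_j^s$. Oddness also gives $\Cov(m_j^s,m_{j'}^s)=0$ for $j\ne j'$. By (\ref{stage}) and (\ref{sum}),
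\begin{equation}\label{total}
\frac1{2N}\sum_ss\,\E[(F^s)^{\T}MF^s]\ge\nu\kappa-7\epsilon-o(1).
\end{equation}

Let $\sigma^s=\sgn(x_{J+1}^s)$, with $\sgn0=1$. At each coordinate $i$, the variables $\xi_{0,i},z_{1,i}^s,\ldots,z_{J,i}^s$ are uncorrelated and have unit variance. By Property~3) of Theorem~\ref{th_SE}, they converge in moments, and hence in law, to independent standard Gaussians. By the same property, $F_i^s$ differs from $\sum_j\sqrt{\Delta_j}u_j(x_{j,i}^s)z_{j,i}^s$ by $o(1)$ in $L^2$. The discontinuity of $\sgn$ has Gaussian measure zero, and bounded moments give uniform integrability. Thus, uniformly in $i$,
\[
\E[(\sigma_i^s-F_i^s)^2]\to\E\Big[\Big(\sgn B_1-\int_0^1\bar u_t\,dB_t\Big)^2\Big]\le\epsilon^2.
\]
Replacing $F^s$ by $\sigma^s$ in (\ref{total}) costs at most $3L\epsilon+o(1)$. After this replacement, the left-hand side is at most $w(M)/N$. Since $\epsilon$ is arbitrary,
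\begin{equation}\label{bounded}
\liminf_{N\to\infty}w(M)/N\ge\nu\kappa.
\end{equation}

\subsection{Removing the Norm Bound}
If Theorem~\ref{th_lower} fails, there is a sequence of matrices with unit rows, entries $o(1)$, and $\limsup w(M)/N<\kappa$. Necessarily $N\to\infty$.

For sign vectors $x$ and $y$, the vectors $p=(x+y)/2$ and $q=(x-y)/2$ have complementary supports, and $x^{\T}My=p^{\T}Mp-q^{\T}Mq$. Filling the zeros of $p$ and $q$ with random signs shows that, for large $N$,
\[
\|M\|_{\infty\to1}\le2w(M)+\sum_i|M_{ii}|\le3N.
\]

We use the factorization form of Grothendieck's theorem~\cite{Pisier}. It provides probability vectors $\beta$ and $\beta'$ such that, for all real vectors $x$ and $y$,
\[
|x^{\T}My|\le2\|M\|_{\infty\to1}\Big(\sum_i\beta_ix_i^2\Big)^{1/2}\Big(\sum_i\beta_i'y_i^2\Big)^{1/2}.
\]
Fix $\zeta\in(0,1/2)$. At most $\zeta N$ indices satisfy $\beta_i+\beta_i'>2/(\zeta N)$. Let $M'$ be obtained by setting their rows and columns to zero. Then $M'$ satisfies Assumption~\ref{ass} with $L=12/\zeta$ and $\nu=(1-2\zeta)^{3/2}$.

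Averaging $x^{\T}Mx$ over the signs at these indices gives $x^{\T}M'x$ plus a constant. Hence $w(M)\ge w(M')$. Applying (\ref{bounded}) to $M'$ and letting $\zeta\to0$ gives a contradiction.

\section{Proof of Theorem~\ref{th_upper}}\label{app_upper}
\subsection{Construction}
The notation in this appendix is local. The integer $\ell$ is fixed below, and then $m\to\infty$.

At level $l\in\{0,\ldots,\ell\}$, a vector in $\mathbb R^n$ is divided into $2^l$ consecutive blocks of length $n_l=2^{-l}n$. We write $\avg$ for the average over the blocks of a level. Let $\Pi_l$ be block diagonal at level $l$, with uniformly random signed permutation matrices as blocks. All these permutations are independent. Let $B_l$ replace each level-$l$ block, with halves $(p,q)$, by its two children $(p+q)/\sqrt2$ and $(p-q)/\sqrt2$. For a Hadamard matrix $H$ of order $m$, put
\[
V_l=B_{l-1}\Pi_{l-1}\cdots B_0\Pi_0,\qquad
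O=(I\otimes m^{-1/2}H)\Pi_\ell V_\ell.
\]
Each column of $V_l$ has exactly one nonzero entry in each level-$l$ block, equal to $\pm2^{-l/2}$. Hence $\sqrt n\,O$ is a Hadamard matrix. Furthermore, $O=U_l\Pi_lV_l$, where $U_l$ is orthogonal, block diagonal at level $l$, and independent of $(\Pi_l,V_l)$.

Put $\delta=2\cdot10^{-7}$ and $\lambda=10^6$. Call $x\in\{\pm1\}^n$ \emph{bad} if $\|Ox-y\|^2\le\delta n$ for some sign vector $y$. It suffices to prove that, with high probability, no $x$ is bad.

For a block $z$, let $\varphi_z(t)$ be the mean of $\cos(tz_i)$ over its entries. With $\theta\sim\mathcal N(0,2\lambda)$, define
\[
Q(z)=\E_\theta|\varphi_z(\theta)|,\qquad
\Gamma_l(x)=\avg\,\ln_+\frac1{2eQ(z)},
\]
where $z$ runs over the blocks of $V_lx$ and $\ln_+=\max\{\ln,0\}$. We show that, with high probability, a bad $x$ must have $\Gamma_l(x)<0.92$ at every level and $\Gamma_l(x)\ge0.92$ at some level.

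We use the bounded-differences inequality for permutations~\cite{McD}. Let $F$ be a function of independent uniform signed permutations of total length $n$. Suppose that one transposition or one sign change alters $F$ by at most $K$. Then $\Pr(|F-\E F|\ge tn)\le2e^{-c_0t^2n/K^2}$ for an absolute constant $c_0>0$.

\subsection{First Moment}
Fix a block $z$ of length $k$ and a vector $b\in\mathbb R^k$. Let $\zeta$ be a uniformly chosen entry of $z$ with a random sign. Then
\[
\E e^{-\lambda(\zeta-b_i)^2}=\E_\theta[\varphi_z(\theta)\cos\theta b_i]\le Q(z).
\]
Bounding the sum over permutations by the sum over all maps gives, for a uniform signed permutation $\Pi$,
\[
\E e^{-\lambda\|\Pi z-b\|^2}\le\frac{k^k}{k!}Q(z)^k\le\{eQ(z)\}^k.
\]
For a fixed orthogonal $U$, the expectation of $\max_{y\in\{\pm1\}^k}e^{-\lambda\|U\Pi z-y\|^2}$ is thus at most $\min\{1,2eQ(z)\}^k$. Multiplying over the blocks and using Markov's inequality, we obtain
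\[
\Pr(x\text{ is bad}\mid V_l)\le e^{\lambda\delta n-n\Gamma_l(x)}.
\]
Now $\ln2+\lambda\delta<0.9$. By a union bound, with high probability every bad $x$ has $\Gamma_l(x)<0.92$ for all $l\le\ell$.

\subsection{Sparse Vectors}
Let $\mathcal W_l$ be the set of vectors with at most $\epsilon n$ nonzero entries whose level-$l$ blocks all have norm at most $\sqrt{n_l}$. We claim that there is an absolute $\epsilon>0$ such that, with high probability,
\begin{equation}\label{sparse}
\|V_lx-w\|\ge0.435\sqrt n
\end{equation}
for all $4\le l\le\ell$, all sign vectors $x$, and all $w\in\mathcal W_l$.

Fix $l$ and $w$, and condition on all permutations except $\Pi_3$. Then $S=V_l^{\T}w$ has the form $V_3^{\T}\Pi_3^{\T}w'$, where the eight level-$3$ blocks $w_j'$ are fixed and have norm at most $\sqrt{n_3}$. Each $S_i$ is $8^{-1/2}$ times a sum of eight independent, randomly signed entries, one from each block. Hence
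\[
\E\cos(\pi S_i)=\prod_{j=1}^8\varphi_{w_j'}(\pi/\sqrt8)\ge(1-\pi^2/16)^8>0.
\]
One entry of $\Pi_3^{\T}w'$ affects eight entries of $S$. Thus $\sum_i\cos(\pi S_i)\ge-0.02n$, except with probability $2e^{-c_1n}$ for an absolute $c_1>0$. For $x_i=\pm1$ we have $1+\cos(\pi S_i)\le\pi^2(S_i-x_i)^2/2$. It follows that $\|S-x\|\ge(1.4/\pi)\sqrt n>0.445\sqrt n$ for all sign vectors $x$.

The set $\mathcal W_l$ contains a $0.01\sqrt n$-net of size at most $\binom n{\lfloor\epsilon n\rfloor}201^{\epsilon n}$. This is at most $e^{c_1n/2}$ for small $\epsilon$. A union bound over the net proves (\ref{sparse}).

\subsection{Typical Levels}
Put $\beta=10^{-6}$. Choose $J\ge1$ such that $\Pr(|\theta|>2^{J/2}\sqrt\epsilon)\le\beta$. For fixed $x$, define
\[
\Delta_l=\avg\sum_{j=0}^{J-1}\E_\theta\left|\varphi_{z'}(2^{-j/2}\theta)-\varphi_z(2^{-(j+1)/2}\theta)^2\right|.
\]
Here $z'$ runs over the blocks of $V_{l+1}x$, and $z$ is its parent in $V_lx$.

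Condition on $V_l$. An entry of $z'$ is $(\pm z_i\pm z_{i'})/\sqrt2$, with independent signs and a uniform pair $i\ne i'$. Thus $\varphi_{z'}(t)$ has mean $\varphi_z(t/\sqrt2)^2+O(1/n_l)$, uniformly in $t$. Its variance is $O(1/n_l)$ by bounded differences. Hence $\E[\Delta_l\mid V_l]=o(1)$. One transposition or sign change alters $n\Delta_l$ by at most $8J$. Therefore, for large $n$,
\[
\Pr(\Delta_l>2^{-J}\beta\mid V_l)\le2e^{-c_2n},
\]
where $c_2>0$ depends only on $J$ and $\beta$.

Set $W=\lceil1/c_2\rceil$ and $\ell=4+WJ$. Split the levels $4,\ldots,\ell-1$ into $W$ windows of $J$ consecutive levels. The probability that every window contains a level with $\Delta_l>2^{-J}\beta$ is at most $(2J)^We^{-n}=o(2^{-n})$. Thus, with high probability, every $x$ has a window $l,\ldots,l+J-1$ with no such level.

For this window, let $z'$ run over the blocks of $V_{l+J}x$, and let $z$ be its ancestor in $V_lx$. Put
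\[
r(z')=\E_\theta\left|\varphi_{z'}(\theta)-\varphi_z(2^{-J/2}\theta)^{2^J}\right|.
\]
Squaring is $2$-Lipschitz on $[-1,1]$. Telescoping over the $J$ levels therefore gives $\avg r(z')\le\beta$.

\subsection{Completion of the Proof}
Suppose that the three high-probability events above hold and that $x$ is bad. Let $l$ be the start of its window. For each block $z$ of $V_lx$, put $\bar z=z\min\{1,\sqrt{n_l}/\|z\|\}$. The blocks of $Ox$ have the same norms as those of $V_lx$, while the blocks of a sign vector have norm $\sqrt{n_l}$. Hence $\sum_z\|z-\bar z\|^2\le\delta n$.

Let $w$ keep the entries $\bar z_i$ for which $|z_i|>\epsilon^{-1/2}$, and be zero elsewhere. Since $\|V_lx\|^2=n$, we have $w\in\mathcal W_l$. Define
\[
s(z)=\frac1{n_l}\sum_{i:\,|z_i|\le\epsilon^{-1/2}}\bar z_i^2\in[0,1].
\]
By (\ref{sparse}), $\avg s(z)\ge(0.435-\sqrt\delta)^2>0.188$.

For $|t|\le1$ we have $|\cos t|\le1-t^2/3$. Hence $|\varphi_z(2^{-J/2}\theta)|^{2^J}\le e^{-\theta^2s(z)/3}$ whenever $|\theta|\le2^{J/2}\sqrt\epsilon$. Each descendant $z'$ of $z$ at level $l+J$ thus satisfies
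\[
Q(z')\le\{1+4\lambda s(z)/3\}^{-1/2}+\beta+r(z').
\]
The first term is at least $1/1200$. The other two therefore increase the logarithm of this bound by at most $1200\{\beta+r(z')\}$.

For $s\in[0,1]$, we also have
\[
\ln_+\frac{\sqrt{1+4\lambda s/3}}{2e}\ge5s-0.01.
\]
This is trivial for $s\le0.002$. On $[0.002,1]$ the left-hand side is concave, and it exceeds $2$ and $5.3$ at the two endpoints. Consequently,
\[
\Gamma_{l+J}(x)\ge5\cdot0.188-0.01-2400\beta>0.92.
\]
This contradicts the first-moment bound, so no $x$ is bad.

\end{document}
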